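\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times,fullpage}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\sO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

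\title{Flatness along a nef canonical class and abundance in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,B)$ be a projective pair of any dimension over an algebraically closed field of characteristic $p>0$, such that $L=K_X+B$ is nef and not big. For log canonical pairs, abundance predicts that $X$ is covered by $L$-trivial curves. We prove this for arbitrary pairs, with one exception: the case in which $X$ is \emph{flat along $L$}. In that case the numerical dimension $\nu$ of $L$ drops on the singular locus, and all Chern classes of $X$ vanish against $L^{\nu}$.

As an application, we prove $\kappa(L)=\nu(L)$ for smooth varieties of Picard number two that are not flat along $L$, if the ground field is $\overline{\mathbb F}_p$ or the Albanese variety is trivial. The proofs use neither non-vanishing, nor resolution, nor the minimal model program. The flat case remains open.
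\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In positive characteristic, the Minimal Model Program (MMP) is best understood in dimension three. Minimal models of log canonical (lc) threefold pairs in characteristic $>3$ were constructed in a series of papers including \cite{HX15,CTX15,Bir16,HNT20,HW22}. The following conjecture describes their geometry, and it is expected in all dimensions.

\medskip
\noindent\textbf{Abundance conjecture.}
If $(X,B)$ is a projective lc pair over an algebraically closed field and $K_X+B$ is nef, then $K_X+B$ is semi-ample.

\begin{remark}
In characteristic $0$, a proof in all dimensions was recently given in \cite{OAI26c}; see also \cite{HJL26}. These proofs lift sections from a boundary divisor by methods that are special to characteristic $0$.
\end{remark}

Consider lc threefold pairs in characteristic $>3$. Building on \cite{XZ19,Wit21}, Xu proved non-vanishing, and he proved abundance when the Kodaira dimension is positive or the nef dimension is at most two \cite{Xu22}. He then treated numerical dimension two \cite{Xu23}. Numerical dimension one was settled by Bernasconi, Witaszek and Xu for $p>42$ \cite{BWX26}, and by OpenAI for $p>3$ \cite{OAI26a,OAI26b}. After \cite{Xu22}, the whole difficulty was to exclude a non-big divisor $K_X+B$ of maximal nef dimension. The same problem arises in every dimension.

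\begin{question}\label{question}
Suppose that $K_X+B$ is nef and not big. Is $X$ covered by curves on which $K_X+B$ has degree zero?
\end{question}

The threefold proofs start from an effective pluricanonical divisor, modify it by the MMP, and use the fact that it is a surface. In this paper we study Question \ref{question} by a different method, which works in all dimensions, for all $p>0$, and for arbitrary normal singularities. To state the results we need intersection numbers on the would-be fibres of a nef divisor.

Let $L$ be a nef $\Q$-Cartier $\Q$-divisor of numerical dimension $\nu$ on a normal projective variety $X$. We call a subvariety $V$ \emph{transversal} if $\nu(L|_V)=\nu$. A closed subset is \emph{null} if none of its components is transversal. If $U\subseteq X$ is open with null complement, there is a well-defined degree map on the Chow group (see Subsection \ref{along})
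$$\int_L:A_\nu(U)\to\Q,\qquad [W]\mapsto L^\nu\cdot\overline W .$$

\begin{definition}\label{flat}
Let $U$ be the smooth locus of $X$. Let $\pi:\PP(\Omega_U)\to U$ be the bundle of rank one quotients, with tautological class $\xi$. We say that $X$ is \emph{flat along $L$} if

\noindent (F1) $\Sing X$ is null,

\noindent (F2) $\int_L\pi_*(\xi\cap[W])\geq0$ for every subvariety $W\subseteq\PP(\Omega_U)$ of dimension $\nu+1$, and

\noindent (F3) $\int_Lc_i(\Omega_U)\cap\alpha=0$ for all $i\geq1$ and all $\alpha\in A_{\nu+i}(U)$.
\end{definition}

If $L$ is semi-ample, a subvariety is transversal exactly when it dominates the base of the fibration defined by $L$. The basic example of flatness is then a fibration whose generic fibre is an abelian variety. Our main result is the following.

\begin{theorem}[Theorem \ref{main}]\label{intromain}
Let $X$ be a normal projective variety of dimension $n$ over an algebraically closed field of characteristic $p>0$. Let $L$ be a nef $\Q$-Cartier $\Q$-divisor with $\nu=\nu(L)<n$, and suppose that
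\begin{equation}\label{hyp}
K_X\cdot L^\nu\cdot H^{n-\nu-1}\leq0\quad\text{for some ample divisor }H.
\end{equation}
Then either $X$ is covered by $L$-trivial curves, or $X$ is flat along $L$.
\end{theorem}

Condition \eqref{hyp} holds if $L=K_X+B$. If $-K_X$ is pseudo-effective, it holds for every non-big nef $L$. For pairs we obtain the following answer to Question \ref{question}.

\begin{theorem}[Theorem \ref{pairs}]\label{intropairs}
Let $(X,B)$ be a projective pair over an uncountable algebraically closed field of characteristic $p>0$, such that $L=K_X+B$ is nef and not big. Then $X$ is covered by $L$-trivial curves in each of the following cases:

\noindent (1) some component of $\Sing X\cup\Supp B$ is transversal;

\noindent (2) $\Sing X$ is null and some Chern class of positive degree is non-zero against $L^\nu$, that is, (F3) fails;

\noindent (3) there is an $L$-trivial curve through the general point of some transversal subvariety.
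\end{theorem}

For example, let $\nu=1$. Then it suffices that $L$ be positive on one curve in $\Sing X$, or that $L$-trivial curves sweep out one surface on which $L$ is not numerically trivial. A smooth minimal fourfold with $\nu=1$ and $c_3\cdot K_X\neq0$, or with $\nu=2$ and $c_2\cdot K_X^2\neq0$, has nef dimension at most three.

When the would-be fibres have Picard number one, we obtain the whole fibration (Theorem \ref{picard}). In particular we get the following cases of abundance.

\begin{theorem}[Corollary \ref{rhotwo}]\label{introrho}
Let $(X,B)$ be a projective pair over an algebraically closed field $k$ of characteristic $p>0$, with $X$ smooth of Picard number two. Assume that $k=\overline{\mathbb F}_p$ or that $\mathrm{Alb}(X)=0$. If $L=K_X+B$ is nef and $X$ is not flat along $L$, then $\kappa(L)=\nu(L)$. If moreover $\nu(L)=1$, then $L$ is semi-ample.
\end{theorem}

\begin{remark}
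We do not prove the abundance conjecture. We leave Question \ref{question} open when $X$ is flat along $L$. This includes the case $\nu=n-1$ with $\Supp B$ null, where Theorem \ref{intropairs} gives only criterion (3). The flat case cannot be settled under the hypotheses of Theorem \ref{intromain} alone; see Example \ref{example}. We also do not treat the case $\nu(L)<n(L)<n$ in general, where $n(L)$ is the nef dimension.
\end{remark}

\noindent\textbf{Outline of the proof of Theorem \ref{intromain}.}

Suppose that no $L$-trivial curve passes through a very general point. Then the Seshadri constant of $H+tL$ at that point tends to infinity with $t$ (Lemma \ref{seshadri}). So for $q=p^e$ there are divisors $A_e=h_eH+t_eL$, with $h_e/q\to0$, such that $F^e_*\sO_X(A_e)$ is generically generated by $q^n$ sections. We have no control on $t_e$, but intersecting with $L^\nu$ removes it. Hence the divisor on which these sections degenerate has multiplicity $o(q^n)$ at a very general point $x$ of any transversal subvariety (Proposition \ref{small}).

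Thus $F^e_*\sO_X$ is almost free at $x$. We deduce that $x$ is a Cohen--Macaulay point of Hilbert--Kunz multiplicity one, so it is smooth (Lemma \ref{local}). The sections also span almost all of $\sO_{X,x}/\m_x^{[q]}$, which rules out an $L$-trivial curve through $x$ (Proposition \ref{nocurve}). The Seshadri constants are therefore large outside null sets. Finally, determinants of weighted jet bundles give (F2), and the Khovanskii--Teissier inequalities give (F3).

Several ingredients have precedents. The case of strict inequality in \eqref{hyp}, and hence the case of $\Supp B$ in Theorem \ref{intropairs}, is a known consequence of bend and break \cite{MM86,KMM94}. Lemma \ref{seshadri} is an analogue of the growth of Seshadri constants in towers of \'etale covers \cite{DD19}. Frobenius jets were studied in \cite{MS14}. The idea of bounding the drop in rank of a jet map by the multiplicity of its determinant is taken from the non-vanishing proofs in \cite{OAI26c,HJL26}. Property (F3) parallels the vanishing of Chern classes of numerically flat bundles \cite{DPS94}. Chern class criteria for nef divisors on complex Calabi--Yau threefolds go back to \cite{Wil94}. For threefolds with $\nu=1$ and $p>3$, the vanishing of $c_2$ against the canonical cycle of a hypothetical counterexample is a step of \cite{OAI26a}, proved there by a computation on its formal neighbourhood.

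\medskip
\noindent\textbf{Notation and conventions.}

$\bullet$ The ground field $k$ is algebraically closed of characteristic $p>0$. Varieties, subvarieties and curves are integral, and points are closed. We write $F$ for the absolute Frobenius and $q=p^e$.

$\bullet$ A pair $(X,B)$ consists of a normal variety $X$ and an effective $\Q$-divisor $B$ with $K_X+B$ $\Q$-Cartier.

$\bullet$ For $L$ nef and $H$ ample on $X$, the numerical dimension $\nu(L)$ is the largest $i$ with $L^i\cdot H^{\dim X-i}>0$. A curve $C$ is $L$-trivial if $L\cdot C=0$.

$\bullet$ For a subvariety $V$, $\mult_xV$ is the Hilbert--Samuel multiplicity of $\sO_{V,x}$, or $0$ if $x\notin V$. We extend it linearly to cycles. We use intersection theory as in \cite{Ful98}.

$\bullet$ On a smooth variety, $J^l(A)$ is the bundle of $l$-jets of $\sO(A)$. A divisor $A$ on $X$ separates $l$-jets at $x$ if $H^0(X,A)\to\sO_X(A)\otimes\sO_{X,x}/\m_x^{l+1}$ is surjective.

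\section{Preliminaries}

\subsection{Nef reduction map}

\begin{theorem}[{\cite[Theorem 2.1]{BCE02}}; see also {\cite[Subsection 2.2]{Xu22}}]\label{nefred}
Let $k$ be uncountable, and let $L$ be a nef $\Q$-Cartier $\Q$-divisor on a normal projective variety $X$. There is a dominant rational map $f:X\dashrightarrow Z$ to a normal projective variety with the following properties.

\noindent (1) It restricts to a proper morphism with connected fibres between dense open subsets, and $L$ is numerically trivial on these fibres.

\noindent (2) A curve through a very general point is $L$-trivial if and only if $f$ contracts it.
\end{theorem}

The nef dimension is $n(L)=\dim Z$, and $\nu(L)\leq n(L)$ by \cite{BCE02}. Over a countable field we define $n(L)$ after an uncountable algebraically closed extension. We say that $X$ is \emph{covered by $L$-trivial curves} if $n(L)<\dim X$.

\subsection{Two known results}

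The Khovanskii--Teissier inequalities hold in every characteristic. We use the following form.

\begin{theorem}[{\cite[Section 1.6.A]{Laz04}}]\label{KT}
Let $D_1,D_2$ be nef classes on a projective variety $Y$, let $1\leq i\leq\dim Y$, and let $\Gamma$ be a product of $\dim Y-i$ nef classes. Then
$$(D_1\cdot D_2^{i-1}\cdot\Gamma)^i\geq(D_1^i\cdot\Gamma)(D_2^i\cdot\Gamma)^{i-1}.$$
\end{theorem}

The Hilbert--Kunz multiplicity of an $n$-dimensional Noetherian local ring $(R,\m)$ of characteristic $p$ is $\lim_{e}\ell(R/\m^{[q]})/q^n$. It is at least one.

\begin{theorem}[{\cite[Theorem 1.5]{WY00}}]\label{WY}
A complete local domain of characteristic $p$ with Hilbert--Kunz multiplicity one is regular.
\end{theorem}

\subsection{Intersection numbers along a nef divisor}\label{along}

From now on, $X$ is a normal projective variety of dimension $n$ with smooth locus $U$. The divisor $H$ is very ample and $L$ is nef. Replacing $L$ by a multiple, we assume that it is Cartier. Put $\nu=\nu(L)$ and $d=n-\nu$.

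\begin{lemma}\label{residual}
Let $W\subseteq V$ be subvarieties of $X$, and put $c=\dim V-\dim W$. Choose $b>0$ such that $I_W(bH)$ is globally generated. Then $c$ general members of $|I_W(bH)|$ meet $V$ properly, in an effective cycle having $W$ as a component. Consequently:

\noindent (1) $L^{\nu+1}\cdot W=0$ if $\dim W=\nu+1$;

\noindent (2) a subvariety is transversal if and only if it contains a transversal subvariety of dimension $\nu$.
\end{lemma}

\begin{proof}
The linear system is free outside $W$. A general member therefore contains none of finitely many given subvarieties of dimension $>\dim W$. This proves the first assertion. For (1), take $V=X$ and use that $L$ is nef and $L^{\nu+1}\cdot H^{d-1}=0$. The same comparison proves the ``if'' part of (2). For the converse, cut by general members of $|H|$.
\end{proof}

By (2), a null set $N$ contains no transversal subvariety, so $L^\nu$ vanishes on $A_\nu(N)$. The exact sequence
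$$A_\nu(N)\to A_\nu(X)\to A_\nu(X\setminus N)\to0$$
shows that $\int_L$ is well defined on $A_\nu(X\setminus N)$, and that it is compatible with enlarging $N$ to another null set. It is non-negative on effective cycles. By (1),
\begin{equation}\label{killL}
\int_Lc_1(L)\cap\alpha=0\qquad\text{for all }\alpha\in A_{\nu+1}(X\setminus N).
\end{equation}
If $d\geq1$ and $D$ is a Weil $\Q$-divisor, we put $\deg_LD=D\cdot L^\nu\cdot H^{d-1}$. Then $\deg_LL=0$, and $\deg_LD\geq0$ if $D$ is effective.

\section{Jets of $H+tL$}

In this section we show that, in the absence of $L$-trivial curves, adding multiples of $L$ produces arbitrarily many jets.

\begin{lemma}\label{seshadri}
Let $x\in X$ be a point lying on no $L$-trivial curve, and let $a$ be a positive integer. Then for all sufficiently large $t$,
$$(H+tL)\cdot C\geq a\mult_xC\qquad\text{for every curve }C\ni x.$$
\end{lemma}

\begin{proof}
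We prove the statement for the curves in a given subvariety $V\ni x$, by induction on $s=\dim V$. There is nothing to prove if $s=0$.

If $s>0$, then $V$ contains a curve through $x$, and $L$ is positive on it. By Lemma \ref{residual} we get $L\cdot H^{s-1}\cdot V>0$. So we can choose an integer $t\geq0$ with
$$(H+tL)^s\cdot V>a^s\mult_xV .$$
Compare the Hilbert polynomial of $(H+tL)|_V$ with the Hilbert--Samuel polynomial of $\sO_{V,x}$. For $m\gg0$ we find a non-zero section $\sigma$ of $\sO_V(m(H+tL))$ whose germ lies in $\m_x^{am}$. If $x\in C\subseteq V$ and $\sigma|_C\neq0$, then
$$m(H+tL)\cdot C\geq am\mult_xC .$$
This persists when $t$ increases, because $L$ is nef. The remaining curves lie in the finitely many components of $\{\sigma=0\}$ through $x$, to which the induction hypothesis applies.
\end{proof}

For a positive integer $a$, let $U_a$ be the set of $x\in U$ such that $H+tL-aE_x$ is ample on the blow-up of $x$ for some integer $t\geq0$. Here $E_x$ is the exceptional divisor, and we omit pullbacks.

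\begin{proposition}\label{jets}
\noindent (1) A point $x\in U$ belongs to every $U_a$ if and only if it lies on no $L$-trivial curve.

\noindent (2) The set $U_a$ is open. There is an integer $t\geq0$ such that, for all $m\gg0$, the divisor $m(H+tL)$ separates $am$-jets at every point of $U_a$.
\end{proposition}

\begin{proof}
(1) An $L$-trivial curve $C$ through a point of $U_a$ satisfies $H\cdot C>a$. This gives one direction. Conversely, Lemma \ref{seshadri} shows that $H+tL-(a+1)E_x$ is nef for large $t$. Since $H+tL-\delta E_x$ is ample for small $\delta>0$, so is $H+tL-aE_x$.

(2) Let $\mu:Y\to U\times X$ be the blow-up of the diagonal of $U$, with ideal $I$ and exceptional divisor $E$. The fibre of $Y\to U$ over $x$ is the blow-up of $X$ at $x$. For fixed $t$, the locus over which $H+tL-aE$ is relatively ample is open. These loci increase with $t$, so their union $U_a$ is one of them. Fix the corresponding $t$.

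The centre of $\mu$ is smooth and lies in the smooth locus, so $R\mu_*\sO_Y(-jE)=I^j$ for $j\geq0$. By relative Serre vanishing, for $m\gg0$ we have
$$R^1\mathrm{pr}_{1*}\big(I^{am+1}\otimes\mathrm{pr}_2^*\sO_X(m(H+tL))\big)=0\quad\text{on }U_a.$$
Hence $H^0(X,m(H+tL))\otimes\sO_{U_a}\to J^{am}(m(H+tL))|_{U_a}$ is surjective.
\end{proof}

\section{Singularities and trivial curves at transversal points}

In this section and the next we assume:
\begin{equation}\label{standing}
k\text{ is uncountable},\qquad \nu<n=n(L),\qquad \deg_LK_X\leq0 .
\end{equation}
In particular $\nu\geq1$ and $n\geq2$. Our goal here is to prove that $X\setminus U_a$ is null for every $a$.

\subsection{A divisor of small multiplicity}

\begin{lemma}\label{mult}
Let $Z$ be a transversal subvariety of dimension $\nu$. There is a constant $C_Z$ such that, for every effective Weil divisor $\Delta$, the inequality
$$\mult_x\Delta\leq C_Z\deg_L\Delta$$
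holds on a dense open subset of $Z$ (depending on $\Delta$).
\end{lemma}

\begin{proof}
We may assume that $\Delta$ is prime and contains $Z$. Choose $b$ with $I_Z(bH)$ globally generated, and cut $\Delta$ by $d-1$ general members of $|I_Z(bH)|$ as in Lemma \ref{residual}. Let $r$ be the coefficient of $Z$ in the resulting effective cycle. Then
$$r\,(L^\nu\cdot Z)\leq b^{d-1}\deg_L\Delta .$$
Let $x$ be a smooth point of $Z$ on no other component of this cycle. To the local equations of the $d-1$ members, add $\nu$ functions that induce a regular system of parameters on $Z$ at $x$. We get a parameter ideal of $\sO_{\Delta,x}$, whose multiplicity is $r$ by the associativity formula. Hence $\mult_x\Delta\leq r$, and $C_Z=b^{d-1}/(L^\nu\cdot Z)$ works.
\end{proof}

\begin{proposition}\label{small}
Assume \eqref{standing}. Then $\deg_LK_X=0$. Moreover, for all large $e$ there are divisors $A_e=h_eH+t_eL$, with integers $h_e,t_e\geq0$, and exact sequences
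$$0\to\sO_X^{\oplus q^n}\to F^e_*\sO_X(A_e)\to Q_e\to0$$
such that $h_e=o(q)$ and $\deg_L\Delta_e=o(q^n)$. Here $\Delta_e$ is the codimension one cycle of the torsion sheaf $Q_e$.
\end{proposition}

\begin{proof}
By Theorem \ref{nefred}, some point $x_0\in U$ lies on no $L$-trivial curve. Apply Proposition \ref{jets} with $m=\lceil nq/a\rceil$, and let $a$ tend to infinity sufficiently slowly with $e$. We obtain divisors $A_e$ with $h_e=o(q)$ that separate $nq$-jets at $x_0$.

The sheaf $F^e_*\sO_X(A_e)$ has rank $q^n$, and its fibre at a point $x$ is $\sO_X(A_e)\otimes\sO_{X,x}/\m_x^{[q]}$. Since $\m_{x_0}^{nq}\subseteq\m_{x_0}^{[q]}$, we can choose $q^n$ global sections forming a basis of the fibre at $x_0$. They give the exact sequence, and $\Delta_e$ represents the first Chern class of $F^e_*\sO_X(A_e)$.

We recall the standard computation of this class. It suffices to work on $U$. If $I$ is the ideal of the diagonal, then
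$$F^{e*}F^e_*\sO_U(A_e)=\mathrm{pr}_{1*}\big(\mathrm{pr}_2^*\sO_U(A_e)\otimes\sO_{U\times U}/I^{[q]}\big).$$
The associated graded bundle for the $I$-adic filtration is $\sO_U(A_e)$ tensored with the quotient of $\Sym^\bullet\Omega_U$ by the $q$-th powers of one-forms. Locally this quotient has as a basis the $q^n$ monomials with all exponents $<q$, and the average exponent of each variable is $(q-1)/2$. Therefore
$$q\Delta_e\sim q^nA_e+\frac{q^n(q-1)}{2}K_X .$$
Since $\deg_LL=0$, we obtain
$$0\leq\frac{\deg_L\Delta_e}{q^n}=\frac{h_e}{q}\deg_LH+\frac{q-1}{2q}\deg_LK_X .$$
Letting $e\to\infty$ gives $\deg_LK_X\geq0$. Hence $\deg_LK_X=0$, and then $\deg_L\Delta_e=o(q^n)$.
\end{proof}

\subsection{A criterion for regularity}

Let $Q$ be a finite module of dimension $\leq n-1$ over a local ring $(R,\m)$, and let $\mathfrak a$ be an $\m$-primary ideal. We write
$$e_{n-1}(\mathfrak a;Q)=\lim_{i\to\infty}\frac{(n-1)!}{i^{n-1}}\,\ell(Q/\mathfrak a^iQ).$$
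This number does not change under completion, or when $\mathfrak a$ is replaced by a reduction.

\begin{lemma}\label{local}
Let $(R,\m)$ be the completed local ring of a point on a normal variety of dimension $n\geq2$. Suppose that for all large $e$ there is an injective $R$-linear map $\varphi_e:R^{\oplus q^n}\to F^e_*R$ whose cokernel $Q_e$ satisfies $e_{n-1}(\m;Q_e)=o(q^n)$. Then $R$ is regular, and $\dim_kQ_e/\m Q_e=o(q^n)$.
\end{lemma}

\begin{proof}
Choose a reduction $(x_1,\dots,x_n)$ of $\m$. Let $S=k[[x_1,\dots,x_n]]$, with maximal ideal $\n$. The ring $R$ is a normal domain and is finite over $S$. So it is a reflexive $S$-module, of rank $r$ say. Put $N=q^n$.

Let $\psi$ be an injective map between reflexive $S$-modules of the same rank. The double duals of their top exterior powers are free, so $\det\psi\in S$ is defined up to a unit. Factoring $\det\psi$ into primes shows that
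$$\ord_\n\det\psi=e_{n-1}(\n;\coker\psi).$$
This number is additive under composition, and it is the same for $\psi$ and for its dual. By assumption, $\ord_\n\det\varphi_e=o(N)$.

\medskip
\noindent Step 1. We show that $R$ is free over $S$.

Fix an injective $S$-linear map $j:R\to S^{\oplus r}$, with cokernel $T$. Then $F^e_*j$ maps $F^e_*R$ to the free module $(F^e_*S)^{\oplus r}\cong S^{\oplus rN}$. Since $\n^{[q]}$ is a reduction of $\n^q$,
$$\ord_\n\det F^e_*j=e_{n-1}(\n^{[q]};T)=q^{n-1}e_{n-1}(\n;T)=o(N).$$
Let $\psi_e:S^{\oplus rN}\to(R^\vee)^{\oplus N}$ be the $S$-dual of $F^e_*j\circ\varphi_e$. Then $\ord_\n\det\psi_e=o(N)$.

Let $\mathfrak b\subseteq S$ be the image of $\bigwedge^rR^\vee$ in its double dual. The modules $\bigwedge^iR^\vee$ are torsion for $i>r$. So the image of $\bigwedge^{rN}\big((R^\vee)^{\oplus N}\big)$ in its double dual is $\mathfrak b^N$, and therefore $\det\psi_e\in\mathfrak b^N$. If $\mathfrak b\subseteq\n$, this gives $\ord_\n\det\psi_e\geq N$, which is false for large $e$.

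Hence $\mathfrak b=S$. As $S$ is local, some $r$ elements of $R^\vee$ have unit determinant. They define a map $S^{\oplus r}\to R^\vee$ of reflexive modules which is an isomorphism in codimension one, hence an isomorphism. Thus $R=R^{\vee\vee}$ is free.

\medskip
\noindent Step 2. We conclude.

Now $F^e_*R$ is also free over $S$, and $\varphi_e$ is a square matrix over $S$. The corank of a square matrix modulo $\n$ is at most the order of its determinant. Hence
$$\dim_kQ_e/\m Q_e\leq\dim_kQ_e/\n Q_e\leq\ord_\n\det\varphi_e=o(N).$$
It follows that
$$\ell(R/\m^{[q]})=\dim_k(F^e_*R\otimes_Rk)\leq N+o(N).$$
So $R$ has Hilbert--Kunz multiplicity one, and it is regular by Theorem \ref{WY}.
\end{proof}

\subsection{Excluding trivial curves}

\begin{lemma}\label{thick}
Let $C\subseteq X$ be an $L$-trivial curve with ideal sheaf $I$. There is a constant $c_0$ such that
$$h^0\big(\sO_X(hH+tL)\otimes\sO_X/I^j\big)\leq c_0\,j\,(j+h)^{n-1}$$
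for all integers $j\geq1$ and $h,t\geq0$.
\end{lemma}

\begin{proof}
Put $A=hH+tL$. It suffices to bound $h^0(I^i/I^{i+1}\otimes\sO_X(A))$ by a constant times $(i+h+1)^{n-1}$. Since $L\cdot C=0$, there is an integer $c>0$ such that $(cH-tL)|_C$ is globally generated for every $t$.

Let $g:E\to C$ be the exceptional divisor of the blow-up of $I$. It is a projective scheme of dimension $n-1$, and $I^i/I^{i+1}\cong g_*\sO_E(i)$ for all $i$ beyond some $i_0$. Choose a very ample divisor $G$ on $E$ such that $\sO_E(G)\otimes\sO_E(-1)$ and $\sO_E(G-g^*H)$ are globally generated. Then
$$\sO_E\big((i+h+c)G-g^*A\big)\otimes\sO_E(-i)$$
is globally generated, so it has a section which is a non-zero-divisor. For $i\geq i_0$ we get
$$h^0(I^i/I^{i+1}\otimes\sO_X(A))\leq h^0\big(E,(i+h+c)G\big)=O\big((i+h+1)^{n-1}\big).$$
For each of the finitely many $i<i_0$, multiplication by a general section of $(cH-tL)|_C$ gives the bound $O(h+1)$.
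\end{proof}

\begin{proposition}\label{nocurve}
Assume \eqref{standing}, and let $Z$ be a transversal subvariety of dimension $\nu$. Then a very general point $x\in Z$ is a smooth point of $X$ and lies on no $L$-trivial curve.
\end{proposition}

\begin{proof}
Take $A_e,Q_e,\Delta_e$ from Proposition \ref{small}. Choose $x\in Z$ so that the inequality of Lemma \ref{mult} holds at $x$ for every $\Delta_e$. By the associativity formula,
$$e_{n-1}(\m_x;Q_{e,x})=\mult_x\Delta_e\leq C_Z\deg_L\Delta_e=o(q^n).$$
Trivialize $A_e$ at $x$, complete, and apply Lemma \ref{local}. We find that $x$ is smooth and that
\begin{equation}\label{corank}
\dim_k\coker\big(H^0(X,A_e)\to\sO_{X,x}/\m_x^{[q]}\big)=o(q^n).
\end{equation}

Suppose that $C\ni x$ is an $L$-trivial curve, with ideal sheaf $I$. Fix $0<\theta<1$ and put $j=\lceil\theta q\rceil$. For $y\in C$ let $\lambda(y)$ be the length of $\sO_{X,y}/(I^j+\m_y^q)$. This is the dimension of the fibre at $y$ of the sheaf of principal parts of order $q-1$ of the scheme defined by $I^j$. So $\lambda$ is upper semicontinuous. At a general point of $C$, both $X$ and $C$ are smooth. Counting monomials there gives
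$$\lambda(x)\geq\binom{j+n-2}{n-1}(q-j)\geq\frac{j^{n-1}(q-j)}{(n-1)!}.$$

On the other hand, $\sO_{X,x}/(I^j+\m_x^q)$ is a quotient of $\sO_{X,x}/\m_x^{[q]}$. By \eqref{corank}, the image of $H^0(X,A_e)$ in it has codimension $o(q^n)$. The map to it factors through $H^0(\sO_X(A_e)\otimes\sO_X/I^j)$, so Lemma \ref{thick} gives
$$\lambda(x)\leq c_0\,j\,(j+h_e)^{n-1}+o(q^n).$$
Divide both estimates by $q^n$ and let $e\to\infty$. Since $h_e=o(q)$, we obtain
$$\frac{\theta^{n-1}(1-\theta)}{(n-1)!}\leq c_0\,\theta^n .$$
The constant $c_0$ does not depend on $\theta$, so this is false for small $\theta$.
\end{proof}

\begin{corollary}\label{null}
Assume \eqref{standing}. Then $X\setminus U_a$ is null for every $a$. In particular, $\Sing X$ is null.
\end{corollary}

\begin{proof}
Otherwise $X\setminus U_a$ contains a transversal subvariety of dimension $\nu$, by Lemma \ref{residual}. But a very general point of that subvariety lies in $U_a$, by Propositions \ref{nocurve} and \ref{jets}.
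\end{proof}

\section{Flatness along $L$}

We keep the assumptions \eqref{standing}, and the notation $\pi:P=\PP(\Omega_U)\to U$ and $\xi$ of Definition \ref{flat}.

\subsection{Determinants of weighted jets}

\begin{lemma}\label{wronskian}
For every $\varepsilon>0$ there are an open set $U'\subseteq U$ with null complement in $X$, and rational numbers $\eta_1,\eta_2\in[0,\varepsilon]$ and $\tau_1,\tau_2,\lambda$, such that

\noindent (1) $K_X+\eta_1H+\tau_1L$ is semi-ample on $U'$, and

\noindent (2) $\xi+\pi^*(\lambda K_X+\eta_2H+\tau_2L)$ is semi-ample on $\pi^{-1}(U')$.
\end{lemma}

\begin{proof}
Fix an even integer $a>2(n+1)/\varepsilon$ and put $U'=U_a$. Its complement is null by Corollary \ref{null}. Take $t$ as in Proposition \ref{jets}. For large $m$ put $A=m(H+tL)$ and $j=am/2$. Then $J^{2j-1}(A)$ is globally generated on $U'$.

Its determinant is therefore globally generated on $U'$. The graded pieces of this jet bundle are $\Sym^i\Omega_U\otimes\sO(A)$ for $i\leq2j-1$. So the determinant is a positive multiple of
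$$A+\frac{2j-1}{n+1}K_X .$$
This proves (1), with $\eta_1=(n+1)m/(am-1)$.

For (2), let $\mathcal S$ be the kernel of $\pi^*\Omega_U\to\sO_P(1)$. The sheaf $\mathcal J=\pi^*J^{2j-1}(\sO_U)$ is an $\sO_P$-algebra. Its augmentation ideal $\mathcal I$ satisfies $\mathcal I/\mathcal I^2=\pi^*\Omega_U$. Let $\mathfrak a\subseteq\mathcal I$ be the preimage of $\mathcal S$. Locally on $P$, choose a basis of $\pi^*\Omega_U$ whose last $n-1$ members span $\mathcal S$, and lift it to $u_1,\dots,u_n\in\mathcal I$. Then
$$\mathcal J=\sO_P[u_1,\dots,u_n]/(u_1,\dots,u_n)^{2j},\qquad \mathfrak a=(u_1^2,u_2,\dots,u_n).$$
Hence $\mathcal J/\mathfrak a^j$ is locally free, with basis the monomials $u_1^{i_1}\cdots u_n^{i_n}$ satisfying
\begin{equation}\label{simplex}
i_1+2(i_2+\dots+i_n)<2j .
\end{equation}

The bundle $\mathcal E=\pi^*J^{2j-1}(A)\otimes_{\mathcal J}\mathcal J/\mathfrak a^j$ is a quotient of $\pi^*J^{2j-1}(A)$, so it is globally generated on $\pi^{-1}(U')$. It has a filtration with graded pieces
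$$\pi^*\sO(A)\otimes\sO_P(i)\otimes\Sym^s\mathcal S,\qquad i,s\geq0,\quad i+2s<2j .$$
Let $\beta_j$ and $\alpha_j$ be the averages of $i_1$ and $i_2$ over the monomials \eqref{simplex}. Since $c_1(\mathcal S)=\pi^*K_X-\xi$, the determinant of $\mathcal E$ is a positive multiple of
$$(\beta_j-\alpha_j)\,\xi+\pi^*(\alpha_jK_X+A).$$
The barycentre of the simplex defined by \eqref{simplex} gives $\beta_j/j\to2/(n+1)$ and $\alpha_j/j\to1/(n+1)$. Thus $\eta_2=m/(\beta_j-\alpha_j)$ tends to $2(n+1)/a<\varepsilon$. Dividing by $\beta_j-\alpha_j$ proves (2) for large $m$.
\end{proof}

\subsection{Vanishing of Chern classes}

\begin{lemma}\label{killK}
We have $\int_Lc_1(\Omega_U)\cap\alpha=0$ for every $\alpha\in A_{\nu+1}(U)$.
\end{lemma}

\begin{proof}
For a subvariety $W\subseteq X$ of dimension $\nu+1$, put $\gamma(W)=\int_Lc_1(\Omega_U)\cap[W\cap U]$. If $W$ is null, then $\gamma(W)=0$. If $W$ is transversal, it meets every open set with null complement. Then Lemma \ref{wronskian}(1) and \eqref{killL} give $\gamma(W)\geq-\varepsilon\,(H\cdot L^\nu\cdot W)$ for all $\varepsilon>0$. So $\gamma(W)\geq0$ for every $W$.

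By Lemma \ref{residual}, any given $W$ is a component of an effective cycle representing $(bH)^{d-1}$. The value of $\gamma$ on that cycle is $b^{d-1}\deg_LK_X$, which is zero by Proposition \ref{small}. Hence $\gamma(W)=0$.
\end{proof}

\begin{proposition}\label{chern}
Conditions (F2) and (F3) hold.
\end{proposition}

\begin{proof}
For $\varepsilon>0$, let $U'$ be as in Lemma \ref{wronskian}, and let $D_\varepsilon$ be the divisor in part (2) of that lemma. By \eqref{killL}, Lemma \ref{killK} and the projection formula, a term containing $\pi^*L$ or $\pi^*K_X$ contributes nothing to $\int_L\pi_*$. So, for every $s\geq0$ and every $\beta\in A_{\nu+s}(P)$,
\begin{equation}\label{limit}
\lim_{\varepsilon\to0}\int_L\pi_*(D_\varepsilon^s\cap\beta)=\int_L\pi_*(\xi^s\cap\beta).
\end{equation}

Let $W\subseteq P$ be a subvariety of dimension $\nu+1$. The class $D_\varepsilon\cap[W]$ restricts to an effective class, possibly zero, on $\pi^{-1}(U')$. Hence $\int_L\pi_*(D_\varepsilon\cap[W])\geq0$, and (F2) follows from \eqref{limit}.

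For (F3), define $\sigma_i$ by $\sigma_i\cap\alpha=\pi_*(\xi^{n-1+i}\cap\pi^*\alpha)$. Then $\sigma_0=1$ and $\sigma_1=c_1(\Omega_U)$. Each Chern class of positive degree is a polynomial in $\sigma_1,\sigma_2,\dots$ without constant term. It is therefore enough to prove
$$\int_L\sigma_i\cap[V\cap U]=0$$
for all $i\geq1$ and all subvarieties $V\subseteq X$ of dimension $\nu+i$. We may assume that $V$ is transversal. Put
$$b_s=\int_L\sigma_s\,H^{i-s}\cap[V\cap U],\qquad 0\leq s\leq i .$$
Then $b_0>0$, and $b_1=0$ by Lemma \ref{killK}.

A multiple of $D_\varepsilon$ defines a morphism from $\pi^{-1}(V\cap U')$ to some projective space $\PP^M$. Let $Y$ be the closure of its graph in $\PP(\Omega_X)\times\PP^M$. This is a projective variety over $X$, and its part over $U'$ is $\pi^{-1}(V\cap U')$. It carries a nef $\Q$-Cartier class $D$ extending $D_\varepsilon$. Since $\int_L$ can be computed on $U'$, the numbers
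$$b_s(\varepsilon)=D^{n-1+s}\cdot H^{i-s}\cdot L^\nu\cdot Y\geq0$$
tend to $b_s$ by \eqref{limit}. Theorem \ref{KT}, with $\Gamma=D^{n-1}\cdot L^\nu$, gives
$$0\leq b_i(\varepsilon)\,b_0(\varepsilon)^{i-1}\leq b_1(\varepsilon)^i .$$
Letting $\varepsilon\to0$, we conclude that $b_i=0$.
\end{proof}

\subsection{Proof of Theorem \ref{intromain}}

We prove a more precise statement.

\begin{theorem}\label{main}
Let $X$ be a normal projective variety of dimension $n$ over $k$. Let $L$ be a nef $\Q$-Cartier $\Q$-divisor with $\nu(L)<n$ which satisfies \eqref{hyp}. If $n(L)=n$, then

\noindent (1) equality holds in \eqref{hyp},

\noindent (2) $X$ is flat along $L$, and

\noindent (3) if $k$ is uncountable, a very general point of any transversal subvariety lies on no $L$-trivial curve.
\end{theorem}

\begin{proof}
The hypotheses are preserved by an algebraically closed extension of $k$, and (1) and (2) can be checked after such an extension. Replacing $H$ and $L$ by multiples, we may therefore assume \eqref{standing}. Then (1) is part of Proposition \ref{small}. Assertion (2) is Corollary \ref{null} together with Proposition \ref{chern}.

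Let $V$ be transversal. By Corollary \ref{null}, each $U_a\cap V$ is dense and open in $V$. So a very general point of $V$ lies in every $U_a$, and (3) follows from Proposition \ref{jets}.
\end{proof}

\section{Applications}

We now deduce the remaining statements of the introduction.

\begin{theorem}\label{pairs}
Let $k$ be uncountable, and let $(X,B)$ be a projective pair such that $L=K_X+B$ is nef and not big. In each of the three cases of Theorem \ref{intropairs} we have $n(L)<\dim X$.
\end{theorem}

\begin{proof}
Since $\deg_LL=0$, we have $\deg_LK_X=-\deg_LB\leq0$. Suppose that $n(L)=\dim X$. By Theorem \ref{main}(1) we get $\deg_LB=0$, so $\Supp B$ is null. Parts (2) and (3) of that theorem exclude the other possibilities.
\end{proof}

We say that $X$ has \emph{Picard number one along $L$} if, for every Cartier divisor $D$, there is $\lambda\in\Q$ such that $(D-\lambda H)\cdot L^\nu\cdot W=0$ for all subvarieties $W$ of dimension $\nu+1$. This holds if $\rho(X)=2$ and $1\leq\nu<n$, because $H$ and $L$ then span $N^1(X)_\Q$.

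\begin{theorem}\label{picard}
Let $k$ be uncountable, and let $X$ be a normal $\Q$-factorial projective variety of dimension $n$. Let $L$ be a nef $\Q$-divisor with $1\leq\nu=\nu(L)<n$ which satisfies \eqref{hyp}. Suppose that $X$ has Picard number one along $L$ and is not flat along $L$. Then $n(L)=\nu$.

If moreover $\rho(X)=2$ or $\nu=1$, then $L$ is numerically equivalent to a $\Q$-divisor of Iitaka dimension $\nu$.
\end{theorem}

\begin{proof}
By Theorem \ref{main}, the nef reduction $f:X\dashrightarrow Z$ satisfies $\nu\leq\dim Z<n$. Let $X'$ be the normalized graph of $f$, with projections $\mu:X'\to X$ and $f':X'\to Z$. We omit $\mu^*$ in front of $H$ and $L$. Let $M$ be the pullback to $X'$ of a general very ample divisor on $Z$, and put $A=\mu_*M$. Since $f$ is proper over a dense open subset, $A$ is disjoint from the general fibre of $f$.

\medskip
\noindent Step 1. We show that $\deg_LA=0$.

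Let $Y\subseteq X'$ be the strict transform of a general complete intersection of dimension $\nu$ in $X$. As $L|_Y$ is big, $Y$ is not covered by $L$-trivial curves. So $\dim f'(Y)=\nu$. The fibres of $f'$ have positive dimension, so we can choose a subvariety $W'$ of dimension $\nu+1$ with
$$Y\subseteq W'\subseteq f'^{-1}(f'(Y)).$$
It maps birationally onto $W=\mu(W')$, and $W$ is transversal by Lemma \ref{residual}.

The nef divisor $L+M$ has degree zero on the general fibre of $W'\to f'(Y)$. Thus $(L+M)^{\nu+1}\cdot W'=0$, and so $M\cdot L^\nu\cdot W'=0$. The restriction of $\mu^*A$ to $W'$ is effective and does not dominate $f'(Y)$. It is therefore bounded above by the pullback of an effective divisor on $f'(Y)$, whose class we may take to be a multiple of $M$. Hence $A\cdot L^\nu\cdot W=0$.

Since $H\cdot L^\nu\cdot W>0$, the number $\lambda$ attached to $A$ is zero. In particular $\deg_LA=0$.

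\medskip
\noindent Step 2. We show that $\dim Z=\nu$.

By Step 1 and the projection formula, $M\cdot L^\nu\cdot H^{d-1}=0$. For $\varepsilon>0$, Theorem \ref{KT} gives
$$\big(M\cdot(L+\varepsilon H)^\nu\cdot H^{d-1}\big)^{\nu+1}\geq\big(M^{\nu+1}\cdot H^{d-1}\big)\big((L+\varepsilon H)^{\nu+1}\cdot H^{d-1}\big)^\nu .$$
The left side is $O(\varepsilon^{\nu+1})$, and the last factor is at least a positive constant times $\varepsilon^\nu$. Therefore $M^{\nu+1}\cdot H^{d-1}=0$, which means that $\dim Z\leq\nu$.

\medskip
\noindent Step 3. We prove the last assertion.

We have $\kappa(A)\geq\dim Z=\nu$. It suffices to show that $A\equiv cL$ for some rational $c>0$, since then also $\kappa(A)\leq\nu$.

If $\rho(X)=2$, this holds because $A$ and $L$ are non-zero pseudo-effective classes which vanish on a curve in a general fibre of $f$.

If $\nu=1$, then $Z$ is a curve, $f$ is a morphism, and $A$ is a sum of fibres. Choose $c>0$ with $(A-cL)\cdot H^{n-1}=0$. By Step 1 we also have $(A-cL)^2\cdot H^{n-2}=0$. The Hodge index theorem, in the form of \cite[Theorem 9.6.3]{Kle05}, gives $A\equiv cL$.
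\end{proof}

\begin{corollary}\label{rhotwo}
Let $X$ be a smooth projective variety with $\rho(X)=2$. Assume that $k=\overline{\mathbb F}_p$ or that $\mathrm{Alb}(X)=0$. Let $L$ be a nef $\Q$-divisor such that $L=K_X+B$ for some $B\geq0$, or such that $-K_X$ is pseudo-effective. If $X$ is not flat along $L$, then $\kappa(L)=\nu(L)$. If moreover $\nu(L)=1$, then $L$ is semi-ample.
\end{corollary}

\begin{proof}
Under either assumption on $k$ and $X$, numerically trivial line bundles on $X$ are torsion. So the cases $\nu=0$ and $\nu=n$ are clear. In the other cases \eqref{hyp} holds, and we apply Theorem \ref{picard} over an uncountable algebraically closed extension $K$ of $k$. We get an integer $m>0$ and a numerically trivial line bundle $N$ on $X_K$ with $\kappa(mL_K+N)=\nu$.

Spread $N$ out over a $k$-variety, and specialize it to a numerically trivial line bundle $N_0$ on $X$. By semicontinuity,
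$$h^0\big(X,i(mL+N_0)\big)\geq h^0\big(X_K,i(mL_K+N)\big)\qquad\text{for all }i.$$
Since $N_0$ is torsion, $\kappa(L)=\nu$.

Let $\nu=1$. Write a multiple of $L$ as $G+G'$, where $G$ moves in a pencil without fixed components and $G'\geq0$. The numbers $G^2\cdot H^{n-2}$ and $G\cdot G'\cdot H^{n-2}$ are non-negative. Their sum is a multiple of $\deg_LG$, which is zero. So the pencil has no base points, and $G'$ is vertical for its Stein factorization $X\to C$. As $G+G'$ is nef, Zariski's lemma shows that $G'$ is a rational combination of fibres. Hence $L$ is semi-ample.
\end{proof}

Finally, the flat alternative of Theorem \ref{intromain} does occur.

\begin{example}\label{example}
Let $k\neq\overline{\mathbb F}_p$, and let $N$ be a non-torsion line bundle of degree zero on an elliptic curve. The surface $X=\PP(\sO\oplus N)$ has two disjoint sections $C_0,C_\infty$ of square zero, and $K_X\sim-C_0-C_\infty$. Put $B=2C_0+2C_\infty$. Then $L=K_X+B\sim C_0+C_\infty$ is nef with $\nu(L)=1$.

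An $L$-trivial curve other than $C_0$ and $C_\infty$ would be a multisection disjoint from both. The pullback of $N$ to it would be trivial, so $N$ would be torsion. Hence $n(L)=2$. The pair $(X,B)$ is not lc. So a positive answer to Question \ref{question} in the flat case has to use the singularities of the pair, which played no role in this paper.
\end{example}

\end{document}
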